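\documentclass[11pt,a4paper]{amsart}
\usepackage[T1]{fontenc}
\usepackage[a4paper,margin=1in]{geometry}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb Z}
\newcommand{\pr}{\mathbf P}
\newcommand{\ex}{\mathbf E}
\newcommand{\cU}{\mathcal U}
\newcommand{\cG}{\mathcal G}
\newcommand{\dd}{\,{\rm d}}

\begin{document}
\title[Strict inequalities for the contact process]
{Strict monotonicity of contact process thresholds under coverings and enhancements}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the critical infection rate of the contact process satisfies
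$$\lambda_c(G)<\lambda_c(H)$$
whenever $G$ and $H$ are infinite connected quasi-transitive graphs and $H$ is a proper quotient or a proper subgraph of $G$. When the fibres are finite, the same holds for the threshold of local survival. We also prove that every nonzero invariant enhancement of finite range, attractive or not, makes the process survive strictly below its critical rate. This answers the enhancement question of Aizenman and Grimmett for the contact process in every dimension. Both results have versions for graphs of bounded degree without any symmetry, with a gap that depends only on local data.
\end{abstract}

\maketitle

\section{Introduction}

This paper is about the contact process $(\xi_t)_{t\geq0}$ on a graph $G$. It is the Markov chain on finite sets of `infected' vertices with transitions
\begin{equation}\label{eq:cp}
A\to A\cup\{y\}\ \text{ at rate }\lambda\, m_G(y,A)\quad(y\notin A),\qquad A\to A\setminus\{y\}\ \text{ at rate }1\quad(y\in A),
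\end{equation}
where $m_G(y,A)$ is the number of edges between $y$ and $A$. All our graphs are infinite, connected and locally finite. They may have multiple edges, but no loops. Started from a single vertex $o$, the process \emph{survives} if with positive probability $\xi_t\neq\emptyset$ for all $t$. It \emph{survives locally} if with positive probability $o\in\xi_t$ for arbitrarily large $t$. The corresponding critical values of $\lambda$ are denoted by $\lambda_c(G)\leq\lambda_s(G)$. They coincide on $\Z^d$ \cite{BG90}, and they can differ on trees \cite{Pem}. For the general theory we refer to the books \cite{Lig85,Lig99}. Many modifications of the graph or of the rates can only help the infection. We ask whether they move the critical values.

For undirected models this question has a long history. Aizenman and Grimmett \cite{AG} raised it for ferromagnets, percolation and the contact process, and they developed a general method for the first two; see also the earlier work of Menshikov \cite{Men} and the corrections in \cite{BBR}. Benjamini and Schramm \cite{BS} asked whether passing to a quotient of a quasi-transitive graph strictly increases the percolation threshold. For free actions this was proved by Martineau and Severo \cite{MS}. Another proof is given in \cite{MPR} and a weighted version in \cite{LXZ}. Connective constants were treated by Grimmett and Li \cite{GL}.

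Less is known when the model has a direction of time. The method of \cite{AG} reroutes a pivotal path inside a box, and a directed path may cross the box too quickly to leave time for a detour. The existing results use other arguments. Andjel and Rolla \cite{AR} obtained strict inequalities for the contact process on $\Z$ with a modified rate at the two ends of the infected region. Terra \cite{Ter} and Leproult and Vares \cite{LV} treated particular enhancements of planar oriented percolation. Couplings were used by de Lima, Ungaretti and Vares \cite{LUV} to show that the threshold of oriented percolation strictly decreases with the dimension, and by Bethuelsen and M\"onch \cite{BM} to compare invariant models of independent long-range percolation. For the contact process the non-strict inequality under a projection goes back to Harris \cite{Har74}, see \cite[Chapter VI]{Lig85}. We know of no earlier general theorem giving strict inequalities for this process, either for coverings or for enhancements.

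We treat quotients and subgraphs together. A \emph{partial covering} of $H$ by $G$ is a map $\pi:D\to V(H)$, defined on a nonempty set $D\subset V(G)$, such that
\begin{equation}\label{eq:cover}
m_G\big(x,\pi^{-1}(v)\big)\geq m_H\big(\pi(x),v\big),\qquad x\in D,\quad v\in V(H).
\end{equation}
Examples are covering maps, quotient maps by groups of automorphisms, the weak covering maps of \cite{MS}, and the identity map on a subgraph $H$ of $G$. Recall that a graph is quasi-transitive if its automorphism group has finitely many orbits of vertices.

\begin{theorem}\label{th:main-cover}
Let $G$ and $H$ be quasi-transitive, and let $\pi$ be a partial covering of $H$ by $G$ which is not an isomorphism of $G$ onto $H$.
\begin{itemize}
\item[(1)] We have $\lambda_c(G)<\lambda_c(H)$.
\item[(2)] If the fibres of $\pi$ are finite, then also $\lambda_s(G)<\lambda_s(H)$.
\end{itemize}
\end{theorem}

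In the second theorem the graph is fixed and the rates change. An \emph{enhancement} is a pair of functions $\beta(y,A)\geq0$ and $\gamma(y,A)\in[0,1]$, where $\beta$ vanishes if $y\in A$ or $A=\emptyset$, and $\gamma$ vanishes if $y\notin A$. The enhanced process has transitions
\begin{equation}\label{eq:enh}
A\to A\cup\{y\}\ \text{ at rate }\lambda\, m_G(y,A)+\beta(y,A),\qquad A\to A\setminus\{y\}\ \text{ at rate }1-\gamma(y,A).
\end{equation}
The enhancement has \emph{finite range} if, for some $\ell$, both functions depend on $A$ only through its intersection with the ball $B(y,\ell)$.

\begin{theorem}\label{th:main-enh}
Let $(\beta,\gamma)$ be an enhancement of finite range on $G$ which is invariant under a quasi-transitive group of automorphisms and is not identically zero. Then there is $\varepsilon>0$ such that the enhanced process survives for all $\lambda>(1-\varepsilon)\lambda_c(G)$, and survives locally for all $\lambda>(1-\varepsilon)\lambda_s(G)$.
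\end{theorem}

In the language of \cite{AG}, every such enhancement of the contact process is essential. The enhanced process does not have to be attractive. For instance, the extra infections may be produced only by isolated infected vertices. (The enhancement in \cite{AR} is not of finite range, so the results of that paper are not contained in ours.) Theorem \ref{th:main-cover} needs neither a free action nor the disjoint tree-lifting property of \cite{MS}. Its analogue for percolation is false, since attaching a leaf to every vertex does not change the percolation threshold. Among its consequences are the inequality $\lambda_c(\Z^d)<\lambda_c(\Z)/d$ for $d\geq2$, and the fact that the tree is the only minimizer of $\lambda_c$ among quasi-transitive regular graphs of a given degree.

The proofs run as follows. We cut the graph into cells of bounded size and interpolate between two processes that differ inside each cell. For a covering, one end of the interpolation is a partly periodized process, in which two vertices of the same fibre share some of their recovery marks. This process still dominates the contact process on $H$, and separating the marks helps the infection. As in \cite{AG}, everything then depends on comparing two derivatives. The main step is to find time for the local modification. We show that for at least half of the total pivotal time, no arrow enters or leaves the pivotal cell during the next $\tau$ units of time, where $\tau>0$ does not depend on the volume. This follows from invariance under a change of the time scale, which bounds the number of pivotal arrows by the total pivotal time. Time dilation and the ghost field are familiar from the proofs of sharpness of the phase transition \cite{BG91,AJ}; here they serve to exclude fast crossings. For non-attractive enhancements we restore monotonicity by requiring the infection to succeed whatever extra infections are added along the way.

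Section \ref{sec:prel} contains the geometric lemmas and the facts on the contact process that we need. In Section \ref{sec:finite} we introduce finite systems of rules and differentiate their success probability. In Section \ref{sec:results} we state the interpolation theorem and the two inequalities for graphs of bounded degree, and we deduce Theorems \ref{th:main-cover} and \ref{th:main-enh}. Sections \ref{sec:proof-int}--\ref{sec:proof-enh} contain the remaining proofs.

\section{Preliminaries}\label{sec:prel}

\subsection{Partial coverings and cells}

We write $B_G(x,r)$, or $B(x,r)$, for the closed ball in the graph distance. Degrees count edges with multiplicity. Let $\pi:D\to V(H)$ be a partial covering. By \eqref{eq:cover}, every path in $H$ starting at $\pi(x)$ lifts to a path in $D$ starting at $x$. Hence $\pi$ is onto, and
\begin{equation}\label{eq:lift}
B_H(\pi(x),r)\subset\pi\big(B_G(x,r)\cap D\big),\qquad \deg_G x\geq\deg_H\pi(x),\qquad x\in D.
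\end{equation}

\begin{definition}\label{def:defect}
A ball in $G$ is \emph{defective} if it contains
\begin{itemize}
\item[(a)] two distinct vertices $y,y'\in D$ with $\pi(y)=\pi(y')$, or
\item[(b)] a vertex $y$ such that $y\notin D$, or $y\in D$ and $\deg_Gy>\deg_H\pi(y)$.
\end{itemize}
\end{definition}

\begin{lemma}\label{lem:defect}
Under the assumptions of Theorem \ref{th:main-cover} there is $R$ such that every ball of radius $R$ in $G$ is defective.
\end{lemma}

\begin{proof}
Let $e_G(x,r)$ be the sum of the degrees of the vertices of $B_G(x,r)$, and define $e_H$ in the same way. We claim that for $x\in D$
\begin{equation}\label{eq:count}
B_G(x,r)\text{ is not defective}\iff e_G(x,r)=e_H(\pi(x),r).
\end{equation}
By \eqref{eq:lift} we can choose in $B_G(x,r)$ one preimage of each vertex of $B_H(\pi(x),r)$. If the two sums are equal, these preimages exhaust $B_G(x,r)$ and have the same degrees as their images, so the ball is not defective. Conversely, if $\deg_Gy=\deg_H\pi(y)$, then \eqref{eq:cover} accounts for all edges at $y$, so $\pi$ maps the neighbours of $y$ to neighbours of $\pi(y)$. Thus a ball $B_G(x,r)$ that is not defective is mapped bijectively onto $B_H(\pi(x),r)$, with degrees preserved. This proves \eqref{eq:count}.

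Suppose that for every $R$ some ball $B_G(x_R,R)$ is not defective. Then $x_R\in D$ and $e_G(x_R,r)=e_H(\pi(x_R),r)$ for $r\leq R$. By quasi-transitivity the pair of sequences $\big(e_G(x_R,\cdot),e_H(\pi(x_R),\cdot)\big)$ takes finitely many values, so one value is taken for infinitely many $R$. Hence there is $x\in D$ with $e_G(x,r)=e_H(\pi(x),r)$ for all $r$. By \eqref{eq:count}, $D=V(G)$ and $\pi$ is a bijection that preserves degrees. Then equality holds in \eqref{eq:cover} and $\pi$ is an isomorphism, a contradiction.
\end{proof}

\begin{lemma}\label{lem:cells}
Let $G$ have degrees at most $\Delta$, and let $R\geq0$ be an integer. Then $V(G)$ has a partition into connected sets $C$, called cells, each of which has at most $K:=\Delta^{2R+3}$ vertices and contains a ball $B(x_C,R+1)$.
\end{lemma}

\begin{proof}
Take a maximal set of centres with mutual distances greater than $2R+2$, and enumerate it. Assign each vertex to the first of its nearest centres. A geodesic from a vertex to its centre stays in the same cell, and the cell of a centre $x$ lies between $B(x,R+1)$ and $B(x,2R+2)$.
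\end{proof}

\subsection{The contact process and its enhancements}

We use the graphical construction \cite{Har78}, with Poisson recovery marks at the vertices and Poisson arrows along the directed edges. If the degrees of $G$ are at most $\Delta$, then
\begin{equation}\label{eq:range}
1/\Delta\leq\lambda_c(G)\leq\lambda_s(G)\leq\lambda_*:=\lambda_s(\Z_+)<\infty.
\end{equation}
The first bound is a comparison with a branching process. The upper bound holds because $G$ contains a ray, and $\lambda_*=\lambda_c(\Z)$ by \cite{DG}.

For a process $\xi$, a set $U\subset V(G)$ and $h\in(0,1]$ put
$$M_h(\xi,U)=1-\ex\exp\Big(-h\int_0^\infty|\xi_t\cap U|\dd t\Big).$$
Add a \emph{ghost vertex} $\partial$, which never recovers and is infected at rate $h$ by each infected vertex of $U$. Then $M_h(\xi,U)$ is the probability that $\partial$ is eventually infected. Moreover,
\begin{equation}\label{eq:ghost}
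\lim_{h\searrow0}M_h(\xi,U)=\pr\Big[\int_0^\infty|\xi_t\cap U|\dd t=\infty\Big].
\end{equation}
For a non-explosive process and $U=V(G)$ this is the survival probability. For the contact process and a finite nonempty $U$ it is positive exactly when the process survives locally, since $G$ is connected and each infection of a vertex lasts an independent exponential time.

On graphs without symmetry we impose two conditions on an enhancement.
\begin{itemize}
\item[\bf(E1)] There is $M<\infty$ such that $\sum_y\beta(y,A)\leq M|A|$ for all finite $A$.
\item[\bf(E2)] There are $R$ and $a>0$ with the following property. For every vertex $x$ one can find a nonempty set $T\subset B(x,R)$ and a vertex $y\in B(x,R)$ such that
$$\beta(y,A)+\gamma(y,A)\geq a\quad\text{for all finite $A$ with }A\cap B(x,R)=T.$$
\end{itemize}
Condition {\bf(E1)} only prevents explosion. In {\bf(E2)} the nonzero term is $\beta$ if $y\notin T$, and $\gamma$ if $y\in T$.

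\section{Finite systems of rules}\label{sec:finite}

Let $\Lambda$ be a finite union of cells, let $o\in\Lambda$, and put $\Lambda^\partial=\Lambda\cup\{\partial\}$. A \emph{rule} is a map $g$ of the family of subsets of $\Lambda^\partial$ into itself such that $g(\emptyset)=\emptyset$ and $\partial\in g(A)$ whenever $\partial\in A$. It is \emph{supported} in $S$ if, for all $A$,
$$g(A)=(A\setminus S)\cup g(A\cap S)\quad\text{and}\quad g(A\cap S)\subset S.$$
It is \emph{monotone} if it preserves inclusions and \emph{additive} if it preserves unions. For $x\in\Lambda$, $y\in\Lambda^\partial$ and $S\subset\Lambda$ we have the additive rules
$$\kappa_S(A)=A\setminus S,\qquad
\alpha_{xy}(A)=\begin{cases}A\cup\{y\}&\text{if }x\in A,\\ A&\text{otherwise,}\end{cases}\qquad
\varphi_S(A)=\begin{cases}A\cup S&\text{if }A\cap S\neq\emptyset,\\ A&\text{otherwise.}\end{cases}$$
We call $\kappa_x:=\kappa_{\{x\}}$ a \emph{recovery} and $\alpha_{xy}$ an \emph{arrow}.

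Since rules need not be monotone, we let them act on \emph{up-sets}, that is, on nonempty families $\cU$ of subsets of $\Lambda^\partial$ that are closed under taking supersets. We define
$$\cU g=\{B:\ B\supset g(A)\text{ for some }A\in\cU\}.$$
This action preserves inclusions of up-sets. A finite word $w=g_1\cdots g_n$ acts letter by letter from left to right. Let $\cU_0=\{A:o\in A\}$. For a finite or infinite word $w=g_1g_2\cdots$ put
$$F(w)=\begin{cases}1&\text{if, for some $n$, every member of $\cU_0g_1\cdots g_n$ contains }\partial,\\0&\text{otherwise.}\end{cases}$$
Thus $F(w)=1$ says that the infection reaches the ghost no matter which extra vertices are infected between the letters. If all letters are monotone, it simply says that the infection started at $o$ reaches the ghost.

For finite words we write $u\preceq v$ if $\cU v\subset\cU u$ for every up-set $\cU$, and $u\sim v$ if both $u\preceq v$ and $v\preceq u$. These relations are preserved by concatenation. As no rule removes $\partial$,
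\begin{equation}\label{eq:Fmono}
u\preceq v\quad\Longrightarrow\quad F(wuw')\leq F(wvw').
\end{equation}
Here and below $w$ is finite, while $w'$ may be infinite.

\begin{lemma}\label{lem:words}
Let $g,g'$ be rules and let $C$ be a cell.
\begin{itemize}
\item[(i)] If $g(A)\subset g'(A)$ for all $A$, then $g\preceq g'$. The identity rule acts as the empty word.
\item[(ii)] If $g'$ is monotone, then $gg'\sim g'\circ g$.
\item[(iii)] If $g$ and $g'$ are supported in disjoint sets, then $gg'\sim g'g$.
\item[(iv)] If $z$ is a finite, possibly empty, word of rules supported in $C$, then $z\kappa_C\sim\kappa_Cz\sim\kappa_C$ and $\kappa_C\preceq z\preceq\varphi_C$.
\end{itemize}
\end{lemma}

\begin{proof}
Parts (i) and (ii) follow from the definitions.

For (iii), let $S,S'$ be the disjoint supports. Take $A\in\cU$ and $B\supset g(A)$. The set $A'=(A\cap S)\cup(B\setminus S)$ contains $A$, so it belongs to $\cU$. The set $g(A')$ is contained in $B$ and agrees with $B$ on $S'$. Hence $g'(g(A'))\subset g'(B)$. This shows that $\cU gg'\subset\cU(g'\circ g)$, and the opposite inclusion is clear. It remains to note that $g'\circ g=g\circ g'$.

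For (iv), let $g$ be supported in $C$. Then $g\kappa_C\sim\kappa_C\circ g=\kappa_C$ by (ii). If $B\supset A\setminus C$, then $g(B)\supset A\setminus C$, with equality for $B=A\setminus C$. Thus $\kappa_Cg\sim\kappa_C$. Finally, $\kappa_C\preceq g\preceq\varphi_C$ by (i), and both $\kappa_C$ and $\varphi_C$ are monotone and idempotent. Induction on the length of $z$ completes the proof.
\end{proof}

\begin{definition}
A \emph{system} on $\Lambda$ is a finite alphabet $\cG$ whose letters are rules (different letters may be the same rule) of two kinds:
\begin{itemize}
\item[$*$] \emph{internal} letters, each assigned to one cell and supported in it;
\item[$*$] \emph{crossing} letters, which are arrows $\alpha_{xy}$ with $y$ outside the cell of $x$, possibly $y=\partial$.
\end{itemize}
The internal letters of a cell $C$ must include one recovery $\kappa_x$ for each $x\in C$ and one arrow for each directed edge inside $C$. We call these letters \emph{basic}. A letter \emph{touches} $C$ if it is internal to $C$ or is a crossing letter with an endpoint in $C$.
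\end{definition}

Fix a rooted spanning tree of $C$. Apply its arrows towards the root in order of decreasing depth, and then its arrows away from the root in order of increasing depth. The resulting word $f_C$ of basic letters satisfies $f_C\sim\varphi_C$. For $T\subset C$ we put
\begin{equation}\label{eq:uv}
u_T=f_C\prod_{x\in C\setminus T}\kappa_x,\qquad v_T=\Big(\prod_{x\in T}\kappa_x\Big)f_C.
\end{equation}
Both words have length at most $3|C|$. The first turns every nonempty configuration in $C$ into $T$. The second fills $C$ if some vertex of $C\setminus T$ is infected, and empties $C$ otherwise.

Now give the letters rates $r=(r_g)_{g\in\cG}$, nonnegative and positive on the basic letters. Let $\omega$ be the Poisson process on $\cG\times(0,\infty)$ in which $g$ occurs at rate $r_g$. We identify $\omega$, and its parts $\omega_{\leq t}$ and $\omega_{>t}$, with the words obtained by reading the marks in chronological order. Set
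$$\theta(r)=\ex F(\omega),\qquad I_g(r)=\int_0^\infty\ex\big[F(\omega_{\leq t}\,g\,\omega_{>t})-F(\omega)\big]\dd t.$$
To see that the integral converges, let $\zeta$ be the first time at which the recoveries of all vertices of $\Lambda$ have occurred consecutively in a fixed order. Then $\ex\zeta<\infty$, locally uniformly in $r$. Either the up-set $\cU_0\omega_{\leq\zeta}$ contains $\emptyset$, or all its members contain $\partial$. Both properties are preserved by every rule. Therefore inserting a rule after time $\zeta$ does not change $F$.

\begin{proposition}\label{prop:russo}
We have
\begin{equation}\label{eq:euler}
\sum_{g\in\cG}r_gI_g(r)=0.
\end{equation}
Moreover, if the rates $r(s)$, $s\in[0,1]$, are affine functions of $s$, then
\begin{equation}\label{eq:russo}
\theta(r(1))-\theta(r(0))=\int_0^1\sum_{g\in\cG}r_g'(s)\,I_g(r(s))\dd s.
\end{equation}
\end{proposition}

\begin{proof}
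Put $|r|=\sum_gr_g$. The letters $g_1,g_2,\dots$ of $\omega$ are independent with law $r/|r|$. They are also independent of the times between the marks, which have mean $1/|r|$. Hence
$$\sum_gr_gI_g(r)=\sum_{n\geq0}\ \sum_g\frac{r_g}{|r|}\,\ex\big[F(g_1\cdots g_n\,g\,g_{n+1}\cdots)-F(g_1g_2\cdots)\big].$$
Inserting an independent letter with law $r/|r|$ after position $n$ does not change the law of the word. So the inner sum vanishes for each $n$, which gives \eqref{eq:euler}.

For a finite horizon $b$, the Margulis--Russo formula for bounded functions of a finite Poisson process \cite[Chapter 19]{LP} reads
$$\frac{\rm d}{{\rm d}s}\,\ex F(\omega_{\leq b})=\sum_gr_g'(s)\int_0^b\ex\big[F(\omega_{\leq t}\,g\,\omega_{(t,b]})-F(\omega_{\leq b})\big]\dd t.$$
The difference in brackets is at most $\mathbf 1_{\{t\leq\zeta\}}$ in absolute value. We integrate over $s$ and let $b\to\infty$. Dominated convergence gives \eqref{eq:russo}.
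\end{proof}

\section{The strict inequalities}\label{sec:results}

Here we state three theorems and derive the main results from them. They are proved in Sections \ref{sec:proof-int}--\ref{sec:proof-enh}.

\subsection{The interpolation theorem}

We change the rates of some internal letters at speeds $c_g\in\mathbb R$, and at the same time we increase all recovery rates at a small speed $\varepsilon$:
\begin{equation}\label{eq:path}
r_g(s)=r_g(0)+s\big(c_g+\varepsilon\mathbf 1_{\{g\text{ is a basic recovery}\}}\big)\geq0,\qquad s\in[0,1].
\end{equation}
For crossing letters $c_g=0$. The gain produced in a cell $C$ is measured by
$$\mathcal D_C(w,w')=\sum_{g\text{ internal to }C}c_g\big[F(wgw')-F(ww')\big].$$
We require the following for every cell $C\subset\Lambda$ and all words $w,w'$ in the alphabet $\cG$.
\begin{itemize}
\item[\bf(A1)] $|C|\leq K$. For every $s$, the letters touching $C$ have total rate at most $\rho$, and each basic letter has rate at least $r_0$.
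\item[\bf(A2)] $\mathcal D_C(w,w')\geq0$.
\item[\bf(A3)] There are words $u,v$ of basic letters of $C$, of length at most $3K$ and not depending on $w,w'$, such that
$$\mathcal D_C(wu,vw')\geq c_0\big[F(w\varphi_Cw')-F(w\kappa_Cw')\big].$$
\end{itemize}

\begin{theorem}\label{th:interp}
Given an integer $K$ and $\rho,r_0,c_0>0$, there is $\varepsilon=\varepsilon(K,\rho,r_0,c_0)\in(0,\frac14]$ such that every system with rates \eqref{eq:path} that satisfies {\bf(A1)}--{\bf(A3)} has $\theta(r(1))\geq\theta(r(0))$.
\end{theorem}

The point is that $\varepsilon$ depends neither on $\Lambda$ nor on how small the rates of the arrows to the ghost are.

\subsection{Graphs of bounded degree}

\begin{theorem}\label{th:cover}
For all $\Delta$ and $R$ there is $\varepsilon>0$ with the following property. Let $G$ have degrees at most $\Delta$, and let $\pi$ be a partial covering of $H$ by $G$ for which every ball of radius $R$ is defective. Then
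$$\lambda_c(G)\leq(1-\varepsilon)\lambda_c(H).$$
If the fibres of $\pi$ are finite, then also $\lambda_s(G)\leq(1-\varepsilon)\lambda_s(H)$.
\end{theorem}

\begin{theorem}\label{th:enh}
For all $\Delta$, $R$ and $a>0$ there is $\varepsilon>0$ with the following property. Let $G$ have degrees at most $\Delta$, and let $(\beta,\gamma)$ satisfy {\bf(E1)}--{\bf(E2)}. Then the enhanced process, started from any vertex, survives for $\lambda>(1-\varepsilon)\lambda_c(G)$ and survives locally for $\lambda>(1-\varepsilon)\lambda_s(G)$.
\end{theorem}

\subsection{Quasi-transitive graphs}

\begin{proof}[Proof of Theorem \ref{th:main-cover}]
Combine Lemma \ref{lem:defect}, Theorem \ref{th:cover} and \eqref{eq:range}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:main-enh}]
Let $\ell$ be the range. The function $\beta$ takes finitely many values and vanishes unless $y$ is within distance $\ell$ of $A$, so {\bf(E1)} holds. Choose $y_0,A_0$ with $a:=\beta(y_0,A_0)+\gamma(y_0,A_0)>0$. The set $T_0=A_0\cap B(y_0,\ell)$ is nonempty. There is $L$ such that every ball $B(x,L)$ contains the image $y=\sigma(y_0)$ of $y_0$ under an element $\sigma$ of the group. Then {\bf(E2)} holds with $R=L+\ell$ and $T=\sigma(T_0)$, and Theorem \ref{th:enh} applies.
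\end{proof}

\begin{corollary}\label{cor:examples}
\begin{itemize}
\item[(i)] If $H$ is a proper subgraph of $G$ and both are quasi-transitive, then $\lambda_c(G)<\lambda_c(H)$ and $\lambda_s(G)<\lambda_s(H)$.
\item[(ii)] Every $k$-regular quasi-transitive graph $H$ other than the tree $\mathbb T_k$ has $\lambda_c(H)>\lambda_c(\mathbb T_k)$.
\item[(iii)] For $d\geq1$ and $k\geq2$ we have $k\lambda_c(\Z^{kd})<\lambda_c(\Z^d)$.
\item[(iv)] On Cayley graphs, $\lambda_c$ takes a continuum of values.
\end{itemize}
\end{corollary}

\begin{proof}
For (i) use the identity of $V(H)$, and for (ii) use the universal covering. For (iii) use the map $(x_1,\dots,x_k)\mapsto x_1+\dots+x_k$ from $(\Z^d)^k$ onto the graph $H$ obtained from $\Z^d$ by repeating each edge $k$ times. This graph has $\lambda_c(H)=\lambda_c(\Z^d)/k$.

Part (iv) follows by an argument known for other strictly monotone parameters, cf.\ \cite{Mar,MS,KP}. Hall \cite{Hall} constructed a finitely generated group $\Gamma$ whose centre is free abelian of countably infinite rank. Index a basis of the centre by the rationals. For $t\in\mathbb R$ let $N_t$ be generated by the basis elements of index less than $t$. Let $G_t$ be the simple Cayley graph of the infinite group $\Gamma/N_t$ with respect to the image of a fixed finite generating set. For $t<t'$ the projection $G_t\to G_{t'}$ is a non-injective partial covering. So $t\mapsto\lambda_c(G_t)$ is strictly increasing.
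\end{proof}

\begin{remark}
A single defect is not enough in Theorem \ref{th:cover}. The map $n\mapsto|n|$ is a partial covering of $\Z_+$ by $\Z$, and the two graphs have the same critical values \cite{DG}; see also \cite{Jung}. The assumption on the fibres in Theorem \ref{th:main-cover}(2) cannot be omitted either. The tree $\mathbb T_{2d}$ covers $\Z^d$, but for large $d$ the standard bounds \cite{Lig85,Lig99} give $\lambda_s(\mathbb T_{2d})\geq1/(2\sqrt{2d-1})>2/d\geq\lambda_s(\Z^d)$.
\end{remark}

\section{Proof of Theorem \ref{th:interp}}\label{sec:proof-int}

Until the last step we fix $s\in[0,1]$ and omit it from the notation.

\subsection{Pivotal cells}

For a cell $C\subset\Lambda$ and $t\geq0$ let
$$P_C(t)=F(\omega)-F(\omega_{\leq t}\,\kappa_C\,\omega_{>t})\in\{0,1\}.$$
We call $C$ \emph{pivotal} at time $t$ if $P_C(t)=1$. Put
$$\Phi_C=\int_0^\infty\ex P_C(t)\dd t\leq\ex\zeta,\qquad\Phi=\sum_C\Phi_C.$$
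By Lemma \ref{lem:words} and \eqref{eq:Fmono},
\begin{equation}\label{eq:signs}
I_g\geq-\Phi_C\ \text{ if $g$ is internal to $C$},\qquad I_g\geq0\ \text{ if $g$ is crossing}.
\end{equation}
The identity \eqref{eq:euler} now controls the crossing letters:
\begin{equation}\label{eq:crossing}
\sum_{g\text{ crossing}}r_gI_g=-\sum_{g\text{ internal}}r_gI_g\leq\rho\,\Phi.
\end{equation}

\subsection{Time for a detour}

Let $\tau=1/(8\rho)$. Let $E_C(t)$ be the event that $P_C(t)=1$ and that no crossing letter touching $C$ occurs during $(t,t+\tau]$.

\begin{lemma}\label{lem:quiet}
We have $\displaystyle\sum_C\int_0^\infty\pr[E_C(t)]\dd t\geq\Phi/2$.
\end{lemma}

\begin{proof}
Let $t_0=0$, and let $t_1<t_2<\dots$ be the times of the crossing letters that touch $C$. By Lemma \ref{lem:words}(iii)--(iv), $\kappa_C$ commutes with all the other letters. So $P_C$ is constant on each interval $[t_i,t_{i+1})$. If it equals $1$ there, then $E_C(t)$ holds for all $t$ in the interval, except in a final part of length at most $\tau$. Therefore
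\begin{equation}\label{eq:loss}
\int_0^\infty\pr[E_C(t)]\dd t\geq\Phi_C-\tau\,\ex\sum_{i\geq0}P_C(t_i).
\end{equation}

Consider first $i=0$, and let $C_o$ be the cell of $o$. A rule whose support avoids $o$ leaves $\cU_0$ unchanged. Hence $P_C(0)=0$ for $C\neq C_o$, while $P_{C_o}(0)=F(\omega)$. For the same reason, $P_{C_o}(t)=F(\omega_{>t})$ if no letter touching $C_o$ occurs up to time $t$. So $\ex P_{C_o}(t)\geq{\rm e}^{-\rho t}\theta$, and
\begin{equation}\label{eq:initial}
\sum_C\ex P_C(0)=\theta\leq\rho\,\Phi_{C_o}\leq\rho\,\Phi.
\end{equation}

For $i\geq1$ we use the Mecke equation \cite[Theorem 4.1]{LP}. It expresses the expected sum over the marks of a Poisson process as the integral over one added mark. With $g$ ranging over the crossing letters that touch $C$,
\begin{align*}
\ex\sum_{i\geq1}P_C(t_i)&=\sum_gr_g\int_0^\infty\ex\big[F(\omega_{\leq t}\,g\,\omega_{>t})-F(\omega_{\leq t}\,g\,\kappa_C\,\omega_{>t})\big]\dd t\\
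&\leq\sum_gr_g\int_0^\infty\ex\big[F(\omega_{\leq t}\,g\,\omega_{>t})-F(\omega_{\leq t}\,\kappa_C\,\omega_{>t})\big]\dd t
=\sum_gr_g(I_g+\Phi_C).
\end{align*}
The inequality holds because deleting an arrow does not increase $F$. Each crossing letter touches at most two cells. By {\bf(A1)}, \eqref{eq:crossing} and \eqref{eq:initial},
$$\sum_C\ex\sum_{i\geq0}P_C(t_i)\leq\rho\Phi+2\rho\Phi+\rho\Phi=4\rho\Phi.$$
Summing \eqref{eq:loss} over the cells proves the lemma.
\end{proof}

\subsection{The local modification}

Put $n=3K$ and
$$p={\rm e}^{-\rho\tau}\Big(\frac{(r_0\tau/2)^n}{n!}\Big)^2.$$

\begin{lemma}\label{lem:surgery}
For every cell $C$ and $t\geq0$ we have, with $t'=t+\tau/2$,
$$\ex\,\mathcal D_C(\omega_{\leq t'},\omega_{>t'})\geq c_0\,p\,\pr[E_C(t)].$$
\end{lemma}

\begin{proof}
Let $z_1$ and $z_2$ be the words formed by the letters internal to $C$ that occur during $(t,t']$ and $(t',t+\tau]$, respectively. Let $\omega^\circ$ be $\omega$ with these marks deleted. Then $z_1$, $z_2$ and $\omega^\circ$ are independent. Write $w=\omega^\circ_{\leq t'}$ and $w'=\omega^\circ_{>t'}$.

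Suppose that no crossing letter touching $C$ occurs during $(t,t+\tau]$. Then all letters of $\omega^\circ$ in this interval are supported outside $C$, so they commute with every rule supported in $C$. Lemma \ref{lem:words} gives
\begin{align}
F(\omega)&=F(wz_1z_2w')\leq F(w\varphi_Cw'),\label{eq:s1}\\
F(\omega_{\leq t}\,\kappa_C\,\omega_{>t})&=F(w\kappa_Cz_1z_2w')=F(w\kappa_Cw'),\label{eq:s2}\\
\mathcal D_C(\omega_{\leq t'},\omega_{>t'})&=\mathcal D_C(wz_1,z_2w').\label{eq:s3}
\end{align}
Let $E^\circ$ be the event that no crossing letter touching $C$ occurs during $(t,t+\tau]$, that $F(w\varphi_Cw')=1$, and that $F(w\kappa_Cw')=0$. This event depends only on $\omega^\circ$. By \eqref{eq:s1} and \eqref{eq:s2} it contains $E_C(t)$.

Let $u,v$ be the words from {\bf(A3)}. If $u$ has length $k\leq n$, then
$$\pr[z_1=u]\geq{\rm e}^{-\rho\tau/2}\frac{(r_0\tau/2)^k}{k!}\geq\sqrt p,$$
since $r_0\tau\leq\rho\tau<1$. The same bound holds for $\pr[z_2=v]$. On $E^\circ\cap\{z_1=u,\ z_2=v\}$ the quantity \eqref{eq:s3} is at least $c_0$. By {\bf(A2)}, $\mathcal D_C(\omega_{\leq t'},\omega_{>t'})$ is always nonnegative. The lemma follows by independence.
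\end{proof}

\subsection{Conclusion of the proof}

Integrate Lemma \ref{lem:surgery} over $t$, sum over the cells, and use {\bf(A2)} and Lemma \ref{lem:quiet}. This gives
$$\sum_gc_gI_g=\sum_C\int_0^\infty\ex\,\mathcal D_C(\omega_{\leq t},\omega_{>t})\dd t\geq\frac{c_0p}2\,\Phi.$$
By \eqref{eq:signs}, $\sum_{x\in\Lambda}I_{\kappa_x}\geq-K\Phi$. Choose $\varepsilon=\min\{\frac14,\frac{c_0p}{2K}\}$. Then for every $s\in[0,1]$
$$\sum_gr_g'(s)I_g\geq\Big(\frac{c_0p}2-\varepsilon K\Big)\Phi\geq0,$$
and the theorem follows from \eqref{eq:russo}.\hfill$\Box$

\section{Proof of Theorem \ref{th:cover}}\label{sec:proof-cover}

We use the cells and the constant $K$ of Lemma \ref{lem:cells}, and we put
\begin{equation}\label{eq:constants}
\rho=K(3+2\Delta\lambda_*),\qquad r_0=\frac1{4\Delta}.
\end{equation}
Let $\varepsilon$ be given by Theorem \ref{th:interp} for these values and $c_0=1/(4\Delta)$. Fix $\lambda\in[1/(2\Delta),\lambda_*]$, a vertex $o\in D$, a set $U'\subset V(H)$ and $h\in(0,1]$. Put $U=\pi^{-1}(U')$.

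\subsection{Partial periodization of the recovery marks}

For each $x\in D$ and $v\in V(H)$ choose $m_H(\pi(x),v)$ of the directed edges from $x$ to $\pi^{-1}(v)$, and call them \emph{lifted}. This is possible by \eqref{eq:cover}. A vertex as in Definition \ref{def:defect}(b) has an outgoing edge that is not lifted. Each ball $B(x_C,R)$ is defective and $B(x_C,R+1)\subset C$. So we can select in each cell $C$ exactly one object of one of the following types:
\begin{itemize}
\item[(a)] a pair of distinct vertices $y,y'\in C\cap D$ with $\pi(y)=\pi(y')$;
\item[(b)] a directed edge from $y\in C$ to $z\in C$ which is not lifted.
\end{itemize}

For $s\in[0,1]$ we define an additive process $\xi^{(s)}$ on $G$, started from $\{o\}$, by a graphical construction. Each vertex has recovery marks at rate $1-\varepsilon+\varepsilon s$, and each directed edge has arrows at rate $\lambda$, with two exceptions.
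\begin{itemize}
\item[$*$] For a selected pair, the rates of $\kappa_y$ and $\kappa_{y'}$ are both reduced by $(1-s)/4$, and joint recoveries $\kappa_{\{y,y'\}}$ occur at rate $(1-s)/4$.
\item[$*$] The arrows along a selected edge have rate $\lambda(1+s)/2$.
\end{itemize}
Thus $\xi^{(1)}$ is the contact process \eqref{eq:cp} on $G$. Let $\eta$ be the contact process on $H$ with infection rate $\lambda$ and recovery rate $1-\varepsilon$, started from $\{\pi(o)\}$. The next lemma is the usual lifting argument; we check that the joint recoveries do not affect it.

\begin{lemma}\label{lem:lifting}
We have $M_h(\eta,U')\leq M_h(\xi^{(0)},U)$.
\end{lemma}

\begin{proof}
We construct a process $\chi_t\subset\xi^{(0)}_t\cap D$ from the same marks, with $\chi_0=\{o\}$. All recoveries, single or joint, act on $\chi$ as usual. An arrow along a lifted edge from $x$ to $x'$ adds $x'$ if $x\in\chi$ and $\pi(x')\notin\pi(\chi)$. All other arrows are ignored. Then $\pi$ is injective on $\chi_t$ at all times.

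A selected pair lies in one fibre, so a joint recovery removes at most one point of $\chi$. Hence the points of $\pi(\chi)$ are removed one at a time, each at total rate $1-\varepsilon$. A vertex $v\notin\pi(\chi)$ is added to $\pi(\chi)$ at rate
$$\lambda\sum_{x\in\chi}m_H(\pi(x),v)=\lambda\,m_H(v,\pi(\chi)).$$
These rates depend on $\chi$ only through $\pi(\chi)$, so $\pi(\chi)$ has the law of $\eta$. Finally, $|\pi(\chi_t)\cap U'|\leq|\xi^{(0)}_t\cap U|$.
\end{proof}

\subsection{Verification of the assumptions}

Let $\Lambda\ni o$ be a finite union of cells. Consider the system formed by the marks of $\xi^{(s)}$ inside $\Lambda$, together with the arrows $\alpha_{x\partial}$, $x\in U\cap\Lambda$, at rate $h$. Its rates have the form \eqref{eq:path}, and {\bf(A1)} holds with the constants \eqref{eq:constants}.

In a cell of type (a) we have
$$\mathcal D_C(w,w')=\tfrac14\big[F(w\kappa_yw')+F(w\kappa_{y'}w')-F(w\kappa_{\{y,y'\}}w')-F(ww')\big].$$
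Let $A$ be the configuration produced from $\{o\}$ by $w$. Let $Z$ be the set of those $x\in A$ for which the word $w'$, applied to $\{x\}$, leads to a configuration containing $\partial$. All letters are additive, so $F(w\kappa_Sw')=\mathbf 1_{\{Z\setminus S\neq\emptyset\}}$ for $S\subset\Lambda$. It follows that
$$\mathcal D_C(w,w')=\tfrac14\mathbf 1_{\{Z=\{y,y'\}\}}\geq0.$$
For {\bf(A3)} take $u=u_{\{y,y'\}}$ and $v=v_\emptyset$ from \eqref{eq:uv}. Then
$$uv\sim u\kappa_yv\sim u\kappa_{y'}v\sim\varphi_C,\qquad u\kappa_{\{y,y'\}}v\sim\kappa_C,$$
so {\bf(A3)} holds with the constant $\frac14\geq c_0$.

In a cell of type (b) we have $\mathcal D_C(w,w')=\frac\lambda2\big[F(w\alpha_{yz}w')-F(ww')\big]\geq0$. Take $u=u_{\{y\}}$ and $v=v_{\{y\}}$. Then $u\alpha_{yz}v\sim\varphi_C$ and $uv\sim\kappa_C$, so {\bf(A3)} holds with the constant $\lambda/2\geq c_0$.

\subsection{Conclusion of the proof}

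By additivity, $\theta(r(s))$ is the probability that an infection path of $\xi^{(s)}$ leads from $o$ to the ghost within $\Lambda^\partial$. Such paths are finite, so $\theta(r(s))$ increases to $M_h(\xi^{(s)},U)$ as $\Lambda\nearrow V(G)$. Lemma \ref{lem:lifting} and Theorem \ref{th:interp} give
$$M_h(\eta,U')\leq M_h(\xi^{(0)},U)\leq M_h(\xi^{(1)},U).$$
We let $h\searrow0$ and use \eqref{eq:ghost}. Up to a change of time, $\eta$ is the process \eqref{eq:cp} on $H$ with infection rate $\lambda/(1-\varepsilon)$. The choice $U'=V(H)$ shows that the contact process on $G$ survives if $\lambda>(1-\varepsilon)\lambda_c(H)$. If the fibres are finite, the choice $U'=\{\pi(o)\}$ shows that it survives locally if $\lambda>(1-\varepsilon)\lambda_s(H)$.

By \eqref{eq:lift} the degrees of $H$ are at most $\Delta$. By \eqref{eq:range}, both $(1-\varepsilon)\lambda_c(H)$ and $(1-\varepsilon)\lambda_s(H)$ therefore lie in $[1/(2\Delta),\lambda_*)$. So $\lambda$ can be taken arbitrarily close to either of them from above, and the theorem follows.\hfill$\Box$

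\section{Proof of Theorem \ref{th:enh}}\label{sec:proof-enh}

We may assume that $a\leq\frac14$. We use the same cells and the constants \eqref{eq:constants}, and we take $\varepsilon$ from Theorem \ref{th:interp} with $c_0=a$. By \eqref{eq:range} we only need to consider $\lambda\geq1/(2\Delta)$. We may also assume that $\lambda\leq\lambda_*$, because any excess of the infection rate can be included in $\beta$. Fix a starting vertex $o$, a set $U\subset V(G)$ and $h\in(0,1]$.

\subsection{The enhancement rules}

For a cell $C$ let $Q=B(x_C,R)$, and let $T$ and $y$ be given by {\bf(E2)} for $x=x_C$. Let $g^-$ be the identity if $y\notin T$, and let $g^-=\kappa_y$ if $y\in T$. Define
$$g^+(A)=\begin{cases}A\cup\{y\}&\text{if }A\cap Q=T,\\ g^-(A)&\text{otherwise.}\end{cases}$$
Since $T\neq\emptyset$, this is a rule supported in $C$. In general it is not monotone.

Let $\Lambda\ni o$ be a finite union of cells. Our system has recoveries at rate $1-\varepsilon+\varepsilon s$, arrows along the directed edges inside $\Lambda$ at rate $\lambda$, and arrows $\alpha_{x\partial}$, $x\in U\cap\Lambda$, at rate $h$. In each cell we add the letter $g^+$ at rate $as$. If $y\in T$, we also reduce the rate of $\kappa_y$ by $as$. The rates have the form \eqref{eq:path}, condition {\bf(A1)} holds, and
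$$\mathcal D_C(w,w')=a\big[F(wg^+w')-F(wg^-w')\big].$$
As $g^-(A)\subset g^+(A)$ for all $A$, Lemma \ref{lem:words}(i) gives {\bf(A2)}.

For {\bf(A3)} take $u=u_T$ and $v=v_{T\setminus\{y\}}$. It suffices to show that
\begin{equation}\label{eq:gadget}
ug^-v\sim\kappa_C\qquad\text{and}\qquad\varphi_C\preceq ug^+v.
\end{equation}
The letters of $ug^-v$ are monotone and their composition is $\kappa_C$, which proves the first relation. For the second one we identify $u$ and $v$ with the compositions of their letters. Every member of $\cU ug^+v$ contains a set $v(g^+(B))$ with $B\supset u(A)$ and $A\in\cU$. We have to check that this set contains $\varphi_C(A)$. It contains $A\setminus C$, which is enough if $A\cap C=\emptyset$. If $A\cap C\neq\emptyset$, then $B\supset T$, and there are two cases.
\begin{itemize}
\item[$*$] If $B\cap Q=T$, then $y\in g^+(B)$.
\item[$*$] Otherwise $B$ contains a vertex of $Q\setminus T$, and $g^+$ does not remove it.
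\end{itemize}
In both cases $g^+(B)$ contains a vertex of $C$ outside $T\setminus\{y\}$. Hence $v(g^+(B))\supset C$, and \eqref{eq:gadget} is proved. Theorem \ref{th:interp} now gives
\begin{equation}\label{eq:enh-int}
\theta(r(0))\leq\theta(r(1)).
\end{equation}

\subsection{Comparison with the enhanced process}

Let $\xi$ be the enhanced process \eqref{eq:enh} started from $\{o\}$.

\begin{lemma}\label{lem:domination}
We have $\theta(r(1))\leq M_h(\xi,U)$.
\end{lemma}

\begin{proof}
Take $s=1$, and let $A$ be a state of the enhanced process with the ghost added. Apply the letters to $A'=A\cap\Lambda^\partial$. Each letter changes at most one vertex. By {\bf(E2)}, the letters that add a given vertex have total rate at most the infection rate of that vertex in $A$. Also by {\bf(E2)}, the letters that remove a vertex $x\in A\cap\Lambda$ have total rate $\delta(x,A)\geq1-\gamma(x,A)$, where $\delta(x,A)\in\{1-a,1\}$.

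We can therefore construct $\xi$ together with $\omega$ as follows. If a letter of $\omega$ adds a vertex to $A'$, that vertex is added to $\xi$. If it removes $x$ from $A'$, then $x$ is removed from $\xi$ with probability $(1-\gamma(x,A))/\delta(x,A)$. The remaining infections, and the recoveries outside $\Lambda$, are produced by additional jumps at the appropriate rates. By {\bf(E1)} there is no explosion.

The set $\xi_t\cap\Lambda^\partial$ can only grow between the marks of $\omega$. At a mark $g$ it passes from $A'$ to a superset of $g(A')$. By induction, $\xi_t\cap\Lambda^\partial\in\cU_0\omega_{\leq t}$ for all $t$. Hence the ghost is eventually infected whenever $F(\omega)=1$.
\end{proof}

Let $\eta$ be the contact process on $G$ with infection rate $\lambda$ and recovery rate $1-\varepsilon$, started from $\{o\}$. At $s=0$ the letters $g^+$ have rate zero, and the system is the graphical construction of $\eta$ restricted to $\Lambda$. So $\theta(r(0))$ increases to $M_h(\eta,U)$ as $\Lambda\nearrow V(G)$. From \eqref{eq:enh-int} and Lemma \ref{lem:domination} we get
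$$M_h(\eta,U)\leq M_h(\xi,U).$$
Up to a change of time, $\eta$ is the process \eqref{eq:cp} with infection rate $\lambda/(1-\varepsilon)$. We let $h\searrow0$ and apply \eqref{eq:ghost}. The choice $U=V(G)$ gives the statement on survival, and $U=\{o\}$ gives the statement on local survival.\hfill$\Box$

\end{document}
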